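\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Heights of solutions of $S$-unit equations]
{The heights of the solutions\\ of $S$-unit equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a set of $s$ places of a number field. We prove that the logarithmic
heights of the nondegenerate solutions of $x_0+\cdots+x_n=0$ in $S$-units, apart
from those less than $1$, lie in $O(s)$ intervals of the form $[X,O(s^2)X]$.
The constants do not depend on $S$, and the order of the number of intervals is
best possible. Earlier bounds were exponential in $s$. We obtain a similar result
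for the Subspace Theorem, and a bound $O(s\log 2s)$ for the number of
$S$-integers in an orbit of a given rational map.
\end{abstract}

\maketitle

\section{Introduction}
Evertse~\cite{E84} and van der Poorten and Schlickewei~\cite{PS} proved that for
any $n\geq2$ the equation
\begin{equation}\label{unit}
x_0+x_1+\cdots+x_n=0
\end{equation}
has only finitely many nondegenerate solutions $x=(x_0:\cdots:x_n)$ in $S$-units
of a number field $K$. Here $S$ is a set of $s$ places of $K$ containing the
archimedean ones, and a solution is nondegenerate if no proper nonempty subsum
vanishes. By the work of Evertse, Schlickewei and Schmidt~\cite{ESS}, sharpened by
Amoroso and Viada~\cite{AV}, there are at most $c(n)^s$ such solutions. No bound
polynomial in $s$ is possible, as was shown by Erd\H{o}s, Stewart and
Tijdeman~\cite{EST}.

We normalize the absolute values of $K$ so that $|\cdot|_v$ restricts on $\Q$ to
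$|\cdot|_p^{[K_v:\Q_p]/[K:\Q]}$, where $p\leq\infty$ lies below $v$. We write
$\|x\|_v=\max_j|x_j|_v$ and $h(x)=\sum_v\log\|x\|_v$. The height of a polynomial
is that of its vector of coefficients, and the height of a linear subspace is that
of its vector of Pl\"ucker coordinates. For a finite set $\LL$ of nonzero linear
forms, $h(\LL)$ is the height of the vector made up of $1$ and all their
coefficients. We say that a set of points \emph{occupies at most $M$ ranges of
ratio $\omega$} if those of their heights which are at least $1$ are contained in
$M$ intervals of the form $[X,\omega X]$.

The above upper bounds rest on the Subspace Theorem of Schmidt and Schlickewei.
This concerns the points $x\in K^n\setminus\{0\}$ such that
\begin{equation}\label{schmidt}
\sum_{v\in S}\sum_{j=1}^n\log\frac{\|x\|_v}{|L_{v,j}(x)|_v}\geq(n+\varepsilon)h(x),
\end{equation}
where $L_{v,1},\dots,L_{v,n}$ are linearly independent linear forms for each
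$v\in S$. Its proof does not bound the heights of the solutions, but it does bound
the number of ranges they occupy. The sharpest result of this kind is the interval
theorem of Evertse and Ferretti~\cite{EF}. It applies to a system of inequalities
in which the contribution of each term of (\ref{schmidt}) is prescribed. One passes
to (\ref{unit}) or (\ref{schmidt}) by a device of Mahler, which splits the
solutions among exponentially many systems. As far as we know, all earlier bounds
for the number of ranges which are uniform in $S$ are exponential in $s$, even for
$n=2$. In that case Baker's method is also available, but its estimates involve
the norms of the primes in $S$ (see~\cite{EG}).

We determine the true order of magnitude of this number. Our Theorem~\ref{main}
states that the nondegenerate solutions of (\ref{unit}) occupy at most
\begin{equation}\label{claim}
Cs\ \text{ ranges of ratio }\ Cs^2,\qquad C=C(K,n).
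\end{equation}
On the other hand, for $K=\Q$ and any prescribed ratio, $s/3-O(1)$ ranges may be
needed. Thus the solutions, however numerous, are concentrated at only linearly
many scales. Corollary~\ref{subspace} is the corresponding statement for
(\ref{schmidt}). Like the Subspace Theorem, these results do not locate the ranges.
They do not improve the bounds for the number of solutions, whose true order
remains unknown.

Our proof follows the scheme of Schmidt~\cite{Schmidt}, in the form given to it
in~\cite{E96} and~\cite{EF}, except that we do not use Mahler's device. We work
with $m$ solutions whose valuations are distributed over $S$ in unrelated ways.
The auxiliary polynomial must then belong to $s$ subspaces, one for each place.
When $m$ is only a constant multiple of $s$, the sum of their codimensions can
exceed the dimension of the whole space, so that the usual count gives nothing.
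We show that their intersection is nevertheless large, by means of the local lemma
for subspaces of Ambainis, Kempe and Sattath~\cite{AKS}. We also let the linear
forms vary with the solution, as in the theorem on moving targets of Ru and
Vojta~\cite{RV}. This disposes of the exceptional subspaces without counting them.

Here is the plan. Section 2 contains the lemma on intersections of subspaces,
which we use in section 3 to construct the auxiliary polynomial. In section 4 we
combine this with Evertse's nonvanishing theorem to get a result on sequences of
hyperplanes. In section 5 we attach a hyperplane to each solution of
(\ref{schmidt}). We prove (\ref{claim}) in section 6. In section 7 we show that
it is sharp, and apply it to prime factors and to integral points in orbits.

\section{Intersections of subspaces}
Let $E=E_1\otimes\cdots\otimes E_m$, where the $E_i$ are nonzero vector spaces of
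finite dimension over $K$. For a subspace $U\subset E$ put $\rho(U)=\dim U/\dim E$.
We say that $U$ is \emph{supported on} $I\subset\{1,\dots,m\}$ if
\[
U=U'\otimes\bigotimes_{i\notin I}E_i\quad\text{for some subspace }
U'\subset\bigotimes_{i\in I}E_i .
\]
If $U_1$ and $U_2$ are supported on disjoint sets, then
$\rho(U_1\cap U_2)=\rho(U_1)\rho(U_2)$.

The next lemma, from~\cite{AKS}, is the linear analogue of the local lemma of
Erd\H{o}s and Lov\'asz. We include its short proof.

\begin{lemma}[Ambainis, Kempe, Sattath]\label{local}
Let $(U_e)$ be a finite family of subspaces of $E$, with $U_e$ supported on $I_e$.
Suppose that there are numbers $0\leq p_e<1$ such that, for every $e$,
\[
1-\rho(U_e)\leq p_e\prod_{f\neq e,\ I_f\cap I_e\neq\emptyset}(1-p_f).
\]
Then $\rho(\bigcap_eU_e)\geq\prod_e(1-p_e)$.
\end{lemma}
\begin{proof}
For a set $F$ of indices let $U_F=\bigcap_{f\in F}U_f$. It is enough to prove, by
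induction on $|F|$, that $\rho(U_e\cap U_F)\geq(1-p_e)\rho(U_F)$ for $e\notin F$.
Let $G$ consist of those $f\in F$ with $I_f\cap I_e=\emptyset$. Since
$U_F/(U_e\cap U_F)$ embeds into $U_G/(U_e\cap U_G)$, we have
\[
\rho(U_F)-\rho(U_e\cap U_F)\leq(1-\rho(U_e))\rho(U_G)
\leq p_e\,\rho(U_G)\prod_{f\in F\setminus G}(1-p_f).
\]
Adjoining the elements of $F\setminus G$ to $G$ one at a time and using the
inductive hypothesis, we see that the right side is at most $p_e\rho(U_F)$.
\end{proof}

For each $v\in S$ and $i=1,\dots,m$ let there be given a basis $\mathcal B_{v,i}$
of $E_i$, a function $Z_{v,i}:\mathcal B_{v,i}\to[-2,2]$ with mean value zero, and
a number $w_{v,i}\geq0$. We assume that
\begin{equation}\label{weights}
\sum_{v\in S}w_{v,i}\leq1\qquad(i=1,\dots,m).
\end{equation}

\begin{lemma}\label{inter}
For every $\theta\in(0,1]$ there exists $B>0$, depending only on $\theta$, with
the following property. Let $U_v$ be the span of the tensors
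$b_1\otimes\cdots\otimes b_m$, with $b_i\in\mathcal B_{v,i}$, such that
\begin{equation}\label{Uv}
\sum_{i=1}^m w_{v,i}Z_{v,i}(b_i)\leq\theta\sum_{i=1}^m w_{v,i}+B.
\end{equation}
Then $\rho(\bigcap_{v\in S}U_v)\geq\exp(-m)$.
\end{lemma}
\begin{proof}
Put $\gamma=\theta^2/16$. Since $\exp(-u)\leq2/u^2$ for $u>0$, we can choose
$A=A(\theta)\geq1$ so that
\begin{equation}\label{tail}
\sum_{l\geq A/\sqrt w}\exp(-\gamma l)\leq\frac{\gamma w}{2}\qquad(0<w\leq1),
\end{equation}
where $l$ runs over integers. For $0<t\leq1$ let $I(v,t)=\{i:w_{v,i}\geq t\}$.
We take as indices the pairs $e=(v,I)$ such that $I=I(v,t)$ and
$|I|\geq A/\sqrt t$ for at least one $t$. For such a pair put $I_e=I$ and
$p_e=\exp(-\gamma|I|)$, and let $U_e$ be the span of the tensors
$b_1\otimes\cdots\otimes b_m$, with $b_i\in\mathcal B_{v,i}$, such that
\begin{equation}\label{level}
\sum_{i\in I}Z_{v,i}(b_i)\leq\theta|I|.
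\end{equation}
This subspace is supported on $I$. By Hoeffding's inequality~\cite{Hoe},
\[
1-\rho(U_e)\leq\exp(-\theta^2|I|/8)=p_e^2 .
\]

Fix $i$ and $v$. If $(v,I)$ is an index and $i\in I$, then $w_{v,i}>0$ and
$|I|\geq A/\sqrt{w_{v,i}}$. The sets $I(v,t)$ are nested, so distinct ones have
distinct cardinalities. Hence (\ref{weights}) and (\ref{tail}) give
\[
\sum_{e:\ i\in I_e}p_e\leq\frac\gamma2\qquad(i=1,\dots,m).
\]
In particular $p_e\leq1/2$, so that $1-p_e\geq\exp(-2p_e)$. Therefore
\[
\prod_{f:\ I_f\cap I_e\neq\emptyset}(1-p_f)\geq\exp(-\gamma|I_e|)=p_e,
\qquad\prod_e(1-p_e)\geq\exp(-\gamma m).
\]
Lemma~\ref{local} now shows that $\rho(\bigcap_eU_e)\geq\exp(-m)$.

Take an element of $\bigcap_eU_e$ and expand it in the product basis belonging to
$v$. Each tensor which occurs satisfies (\ref{level}) for all indices $(v,I)$.
For such a tensor
\[
\sum_iw_{v,i}Z_{v,i}(b_i)=\int_0^1\sum_{i\in I(v,t)}Z_{v,i}(b_i)\,dt
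\leq\int_0^1\Big(\theta|I(v,t)|+\frac{2A}{\sqrt t}\Big)dt .
\]
This is (\ref{Uv}) with $B=4A$. Thus $\bigcap_eU_e\subset U_v$ for every $v$.
\end{proof}

\section{The auxiliary polynomial}
In this section and the next we fix integers $R\geq N\geq2$ and a number
$0<\varepsilon\leq1$. Implied constants depend only on $K,N,R,\varepsilon$.
The symbol $O_v(\cdot)$ stands for an error term which is zero when $v$ is finite.

For $i=1,\dots,m$ let $q_i>0$, and let $\LL_i$ be a set of at most $R$ linear
forms over $K$ in a block $X_i$ of $N$ variables. For each $v\in S$ let
$L_{v,i,1},\dots,L_{v,i,N}\in\LL_i$ be linearly independent, and let
$c_{v,i,1},\dots,c_{v,i,N}$ be real numbers. Put
\[
w_{v,i}=\max_j|c_{v,i,j}|,\qquad a_{v,i}=\frac1N\sum_jc_{v,i,j}.
\]
We suppose that, for some $\delta>0$ and all $i$,
\begin{equation}\label{data}
\sum_{v\in S}w_{v,i}\leq1,\qquad\sum_{v\in S}a_{v,i}\leq-\varepsilon,
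\qquad1+h(\LL_i)\leq\delta q_i .
\end{equation}

Let $\theta=1/\lceil8/\varepsilon\rceil$, and let $B$ be given by
Lemma~\ref{inter}. Let $H$ be a parameter which is large in terms of all the above
data, and put $d_i=\lfloor H/q_i\rfloor$. Note that
$d_1+\cdots+d_m\leq m\delta H$. We take for $E_i$ the space of forms of degree
$d_i$ in $X_i$. For each $v\in S$ the products
\[
\prod_{i,j}L_{v,i,j}(X_i)^{b_{ij}},\qquad\sum_jb_{ij}=d_i\quad(i=1,\dots,m),
\]
form a basis of $E$. We call them the \emph{$v$-monomials}.

Consider the list made up of $1$, the coefficients of the forms in $\LL_i$, and
the entries of the inverses of all invertible $N\times N$ matrices with rows in
$\LL_i$. For any place $u$ let $\kappa_{u,i}$ be the logarithm of the largest
$u$-adic absolute value in this list, increased by $1$ if $u$ is archimedean.
Since $|\LL_i|\leq R$, we have $\sum_u\kappa_{u,i}\ll1+h(\LL_i)$. Hence the numbers
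$\kappa_u=\sum_id_i\kappa_{u,i}$ satisfy
\begin{equation}\label{kappa}
\sum_u\kappa_u\ll m\delta H .
\end{equation}
When an ordinary monomial in $E$ is expanded in $v$-monomials, its coefficients
have $u$-adic absolute value at most $\exp(O(\kappa_u))$.

\begin{lemma}\label{aux}
There exists a nonzero $P\in E$ with $h(P)\ll e^mm\delta H$ such that, for each
$v\in S$, every $v$-monomial occurring in $P$ satisfies
\begin{equation}\label{monomial}
\sum_{i,j}c_{v,i,j}\frac{b_{ij}}{d_i}\leq\sum_i(a_{v,i}+\theta w_{v,i})+B.
\end{equation}
\end{lemma}
\begin{proof}
Let $\mathcal B_{v,i}$ consist of the monomials of degree $d_i$ in
$L_{v,i,1},\dots,L_{v,i,N}$, and put
\[
Z_{v,i}=\frac1{w_{v,i}}\Big(\sum_jc_{v,i,j}\frac{b_{ij}}{d_i}-a_{v,i}\Big),
\]
with $Z_{v,i}=0$ if $w_{v,i}=0$. Then $|Z_{v,i}|\leq2$, and $Z_{v,i}$ has mean value
zero by symmetry. By Lemma~\ref{inter} the polynomials satisfying (\ref{monomial})
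form a subspace $U$ with $\dim U\geq e^{-m}\dim E$.

The equations of $U$ say that the coefficients of certain $v$-monomials vanish.
By (\ref{kappa}) each of them has height $O(m\delta H)$. At most $\dim E$ of them
are independent, and $\log\dim E\ll m\delta H$. Hence $h(U)\ll m\delta H\dim E$.
By Siegel's lemma in the form of Bombieri and Vaaler~\cite{BV}, there is a nonzero
$P\in U$ with $h(P)\leq h(U)/\dim U+O(1+\log\dim E)$.
\end{proof}

\section{Sequences of hyperplanes}
We write $h_2$ for the height defined with Euclidean norms at the archimedean
places. For a tuple $\nu=(\nu_{ij})$ of nonnegative integers let
$P_\nu=\prod_{i,j}\frac1{\nu_{ij}!}(\partial/\partial X_{ij})^{\nu_{ij}}P$ and
$\nu_i=\sum_j\nu_{ij}$. We need the following consequence of the sharp Roth lemma
(\cite[Lemma 26]{E96}; see also~\cite[Proposition 12.1]{EF}).

\begin{theorem}[Evertse]\label{evertse}
Let $m,N\geq2$ and $0<\theta\leq1$. Let $d_1,\dots,d_m$ be positive integers with
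$d_i/d_{i+1}\geq2m^2/\theta$. Let $P\neq0$ be a polynomial with algebraic
coefficients in $m$ blocks of $N$ variables, homogeneous of degree $d_i$ in the
$i$-th block. Let $T_1,\dots,T_m$ be linear subspaces of $\overline\Q^N$ of
dimension $N-1$, each with a given basis, such that
\[
d_ih_2(T_i)\geq(N-1)\Big(\frac{3m^2}{\theta}\Big)^m\big(d_1+\cdots+d_m+h_2(P)\big)
\qquad(i=1,\dots,m).
\]
Then $P_\nu(y_1,\dots,y_m)\neq0$ for some $\nu$ with $\sum_i\nu_i/d_i\leq2m\theta$
and some $y_i\in T_i$ whose coordinates in the given bases are rational integers
of absolute value at most $N/\theta$.
\end{theorem}

\begin{theorem}\label{hyper}
There exists $C=C(K,N,R,\varepsilon)$ with the following property. Assume
{\rm(\ref{data})} and
\[
m\geq Cs,\qquad q_{i+1}\geq Cm^2q_i\quad(1\leq i<m),\qquad\delta\leq m^{-Cm}.
\]
For each $i$ let $T_i\subset K^N$ be a hyperplane having a basis of $S$-integral
vectors $y$ such that
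\begin{equation}\label{box}
\log|L_{v,i,j}(y)|_v\leq c_{v,i,j}\,q_i\qquad(v\in S,\ j=1,\dots,N).
\end{equation}
Then $h(T_i)\leq m^{Cm}\delta q_i$ for at least one $i$.
\end{theorem}
\begin{proof}
Suppose the contrary. Then $d_ih_2(T_i)\geq m^{Cm}\delta H/2$ for all $i$. If $C$ is
large, Theorem~\ref{evertse} applies to the polynomial of Lemma~\ref{aux}, and
gives a nonzero number $\xi=P_\nu(y_1,\dots,y_m)\in K$. The $y_i$ are $S$-integral,
so that $|\xi|_v\leq\|P\|_v$ for $v\notin S$. They also satisfy (\ref{box}) up to
an error $O_v(1)$.

Let $v\in S$. The number $\xi$ is the coefficient of $Y^\nu$ in $P(y+Y)$. Expand
$P$ in $v$-monomials and apply the binomial theorem to each factor
$(L_{v,i,j}(y_i)+L_{v,i,j}(Y_i))^{b_{ij}}$. We get
\[
\log|\xi|_v\leq\log\|P\|_v+O(\kappa_v)+\max_{b,b'}\sum_{i,j}q_ic_{v,i,j}b'_{ij},
\]
where $b$ satisfies (\ref{monomial}), $0\leq b'_{ij}\leq b_{ij}$, and
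$\sum_j(b_{ij}-b'_{ij})=\nu_i$. Since $|q_id_i-H|\leq q_i$, we have
\begin{align*}
\sum_{i,j}q_ic_{v,i,j}b'_{ij}
&\leq H\sum_{i,j}c_{v,i,j}\frac{b'_{ij}}{d_i}+\sum_iq_iw_{v,i}\\
&\leq H\sum_i\Big(a_{v,i}+\theta w_{v,i}+w_{v,i}\frac{\nu_i}{d_i}\Big)
+HB+\sum_iq_iw_{v,i}.
\end{align*}
Now sum over all places. By the product formula, (\ref{data}), (\ref{kappa}) and
the bound for $h(P)$,
\[
0\leq H\big(-\varepsilon m+3\theta m+Bs+O(e^mm\delta)\big)+\sum_iq_i .
\]
Here $3\theta\leq3\varepsilon/8$. If $C$ is large, both $Bs$ and the error term are
at most $\varepsilon m/8$. Letting $H\to\infty$ we reach a contradiction.
\end{proof}

\section{Successive minima}
The construction in this section is due to Schmidt (see~\cite{Schmidt}, and
\cite{E96},~\cite{EF} for number fields). We go through it because we need
constants which are independent of $S$. We fix an archimedean place $v_0$, and begin
with a form of Davenport's lemma.

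\begin{lemma}\label{davenport}
Let $g_1,\dots,g_n$ be a basis of a vector space over $K$, and let
$F_1,\dots,F_n$ be independent linear forms on it. Suppose that
$|F_i(g_j)|_{v_0}\ll e^{\mu_j}$, where $\mu_1\leq\cdots\leq\mu_n$. Then, after
renumbering the $F_i$, there are vectors $g'_j=g_j+\sum_{l<j}\beta_{jl}g_l$ with
\[
|F_i(g'_j)|_{v_0}\ll e^{\min\{\mu_i,\mu_j\}}\qquad(i,j=1,\dots,n).
\]
Here $\beta_{jl}\in\mathcal O_K$, and $|\beta_{jl}|_v\ll1$ for all archimedean
$v\neq v_0$. The constants depend only on $K$, $n$ and the constant in the
hypothesis.
\end{lemma}
\begin{proof}
The case $n=1$ is trivial. For $n>1$ there is a nonzero form $F=\sum_i\alpha_iF_i$
vanishing at $g_1,\dots,g_{n-1}$. We may assume that $\alpha_n=1$ and
$|\alpha_i|_{v_0}\leq1$. Then $F_1,\dots,F_{n-1}$ are independent on the span of
$g_1,\dots,g_{n-1}$, and induction provides $g'_1,\dots,g'_{n-1}$. From $F(g'_j)=0$
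we also get $|F_n(g'_j)|_{v_0}\ll e^{\mu_j}$ for $j<n$.

Choose $t_j\in K$ so that $F_1,\dots,F_{n-1}$ vanish at $g_n-\sum_{j<n}t_jg'_j$.
Since $\mathcal O_K$ is a lattice in $\prod_{v\mid\infty}K_v$, there are
$b_j\in\mathcal O_K$ with $|b_j-t_j|_{v_0}\ll1$ and with $|b_j|_v\ll1$ at the other
archimedean places. Put $g'_n=g_n-\sum_{j<n}b_jg'_j$. For $i<n$ we have
$F_i(g'_n)=\sum_j(t_j-b_j)F_i(g'_j)$, whence $|F_i(g'_n)|_{v_0}\ll e^{\mu_i}$.
Finally $F(g'_n)=F(g_n)$ gives $|F_n(g'_n)|_{v_0}\ll e^{\mu_n}$.
\end{proof}

\begin{lemma}\label{minima}
Let $R\geq n\geq2$ and $\varepsilon>0$. There exist $C_1\geq1$ and
$\varepsilon_1\in(0,1]$, depending only on $K,n,R,\varepsilon$, with the following
property. Let $\LL$ be a set of at most $R$ linear forms on $K^n$. Let $x\in K^n$
satisfy {\rm(\ref{schmidt})} with forms $L_{v,j}\in\LL$. Assume that
$h(x)\geq C_1(1+h(\LL))$ and that no form in $\LL$ vanishes at $x$.

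Then there are a subspace $T\ni x$ of dimension $k<n$, a hyperplane $\widehat T$ in
$\bigwedge^{n-k}K^n\cong K^N$ with $h(\widehat T)=h(T)$, and real numbers $c_{v,I}$,
where $v\in S$ and $I\subset\{1,\dots,n\}$, $|I|=n-k$, such that
\[
\sum_{v\in S}\max_I|c_{v,I}|\leq1,\qquad
\frac1N\sum_{v\in S}\sum_Ic_{v,I}\leq-\varepsilon_1,
\]
and such that $\widehat T$ has a basis of $S$-integral vectors $y$ with
\[
\log|L_{v,I}(y)|_v\leq c_{v,I}\,C_1h(x),\qquad\text{where }
L_{v,I}=\bigwedge_{j\in I}L_{v,j}.
\]
\end{lemma}
\begin{proof}
Put $h=h(x)$, $\eta=1+h(\LL)$ and $\lambda_{v,j}=\log(\|x\|_v/|L_{v,j}(x)|_v)$.
The implied constants below depend only on $K,n,R$. For fixed $L\in\LL$ the sum of
$\log(\|x\|_v/|L(x)|_v)$ over all places equals $h$, and its negative terms
contribute $O(\eta)$. Since $|\LL|\leq R$, it follows that
\begin{equation}\label{lambda}
\sum_{v\in S}\sum_j|\lambda_{v,j}|\ll h .
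\end{equation}

For $v\in S$ let $z_v$ be a coordinate of $x$ with $|z_v|_v=\|x\|_v$, and let $A_v$
be the matrix with rows $z_vL_{v,j}/L_{v,j}(x)$. For $v\notin S$ let $A_v$ be the
identity. The twisted height $h_A(y)=\sum_v\log\|A_vy\|_v$ satisfies $h_A(x)=h$ and
$h_A(y)=h(y)+O(h)$. Only boundedly many determinants can be formed from $\LL$, so
\[
\sum_v\log|\det A_v|_v=\sum_{v\in S}\sum_j\lambda_{v,j}+O(\eta).
\]
Choose successively $g_j\in K^n$ of least twisted height $\mu_j$ outside the span of
$g_1,\dots,g_{j-1}$. Minkowski's second theorem over number fields~\cite{BV} says
that $\sum_j\mu_j=\sum_v\log|\det A_v|_v+O(1)$. Thus
\begin{equation}\label{mink}
\mu_1+\cdots+\mu_n=\sum_{v\in S}\sum_j\lambda_{v,j}+O(\eta).
\end{equation}
Since $\mu_1\geq-O(h)$, we get $|\mu_j|\ll h$ for all $j$.

If $C_1$ is large, (\ref{schmidt}) and (\ref{mink}) give
$\mu_n\geq h+\varepsilon h/(2n)$. Let $k_0$ be the least index such that $x$ lies in
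the span of $g_1,\dots,g_{k_0}$. Then $\mu_{k_0}\leq h$. Hence for some $k$ with
$k_0\leq k<n$ we have
\begin{equation}\label{gap}
\mu_{k+1}-\mu_k\geq\frac{\varepsilon h}{2n^2}.
\end{equation}
Let $T$ be the span of $g_1,\dots,g_k$, which contains $x$.

By Minkowski's theorem applied in $K$, we can multiply each $g_j$ by a scalar so
that $\|A_vg_j\|_v\leq1$ for $v\neq v_0$ and $\|A_{v_0}g_j\|_{v_0}\ll e^{\mu_j}$.
Apply Lemma~\ref{davenport} to the rows of $A_{v_0}$, and renumber the $L_{v_0,j}$
accordingly. Put $I_0=\{k+1,\dots,n\}$. The vectors $y_J=\bigwedge_{j\in J}g'_j$,
with $|J|=n-k$ and $J\neq I_0$, are $S$-integral. They form a basis of the hyperplane
\[
\widehat T=\{y:\ y\wedge g_1\wedge\cdots\wedge g_k=0\},
\]
whose height is $h(T)$.

Expanding the determinants $L_{v,I}(y_J)$ we obtain
$\log|L_{v,I}(y_J)|_v\leq\gamma_{v,I}$ for all $J\neq I_0$, where
\begin{align*}
\gamma_{v,I}&=-\sum_{j\in I}\lambda_{v,j}+O_v(1)&&(v\neq v_0),\\
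\gamma_{v_0,I}&=\sum_{j\in I}(\mu_j-\lambda_{v_0,j})+O(1)&&(I\neq I_0),\\
\gamma_{v_0,I_0}&=\sum_{j\in I_0}(\mu_j-\lambda_{v_0,j})-(\mu_{k+1}-\mu_k)+O(1).
\end{align*}
In the last line we used that $J$ contains an index at most $k$. By (\ref{lambda})
we have $\sum_v\max_I|\gamma_{v,I}|\ll h$. Each $j$ belongs to the same number of
sets $I$, so (\ref{mink}) and (\ref{gap}) give
\[
\sum_{v\in S}\sum_I\gamma_{v,I}\leq-\frac{\varepsilon h}{2n^2}+O(\eta).
\]
For large $C_1$ the lemma follows, with $c_{v,I}=\gamma_{v,I}/(C_1h)$.
\end{proof}

\section{The main result}
\begin{lemma}\label{moving}
Let $R\geq n\geq2$ and $\varepsilon>0$. There exists $C=C(K,n,R,\varepsilon)$ with
the following property. Let $m\geq Cs$ and $\delta>0$. For $i=1,\dots,m$ let $\LL_i$
be a set of at most $R$ nonzero linear forms on $K^n$, and let $x^{(i)}\in K^n$
satisfy {\rm(\ref{schmidt})} with forms taken from $\LL_i$. Suppose that
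\[
1+h(\LL_i)\leq\delta h(x^{(i)})\quad(i\leq m),\qquad
h(x^{(i+1)})\geq Cm^2h(x^{(i)})\quad(i<m).
\]
Then some $x^{(i)}$ lies in a proper subspace of $K^n$ of height at most
$m^{Cm}\delta h(x^{(i)})$.
\end{lemma}
\begin{proof}
If $m^{Cm}\delta\geq1$ we take the line through $x^{(1)}$. If a form in $\LL_i$
vanishes at $x^{(i)}$ we take its kernel. Otherwise, for large $C$,
Lemma~\ref{minima} applies to every $x^{(i)}$. At least $m/n$ of these points give
the same value of $k$. We apply Theorem~\ref{hyper} to the corresponding hyperplanes
$\widehat T_i$, with $q_i=C_1h(x^{(i)})$ and with $\varepsilon_1$ in place of
$\varepsilon$. The nonzero exterior products of $n-k$ forms in $\LL_i$ form a set of
cardinality at most $R^n$ and of height $O(1+h(\LL_i))$, so that (\ref{data}) holds
with $O(\delta)$ in place of $\delta$. Since $x^{(i)}\in T_i$ and
$h(T_i)=h(\widehat T_i)$, the lemma follows.
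\end{proof}

We shall use a simple remark. Let $\omega>1$, and suppose that a subset of a
projective space over $K$ contains no $m$ points of height at least $1$ whose
consecutive heights have ratios at least $\omega$. Then it occupies fewer than $m$
ranges of ratio $\omega$. Indeed, it suffices to start each interval at the least
height not yet covered, which exists by Northcott's theorem.

\begin{theorem}\label{main}
Let $K$ be a number field and let $n\geq2$. There exists $C=C(K,n)$ such that, for
every set $S$ of $s$ places of $K$ containing the archimedean ones, the nondegenerate
solutions of $x_0+\cdots+x_n=0$ in $S$-units occupy at most $Cs$ ranges of ratio
$Cs^2$.
\end{theorem}
\begin{proof}
Let $C_2\geq2$ be admissible in Lemma~\ref{moving} for $R=n+1$, $\varepsilon=1/n$
and each of the dimensions $2,\dots,n$. Put
\[
m=\lceil C_2s\rceil,\qquad\omega=2C_2m^2,\qquad\Lambda=m^{C_3m},
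\]
where $C_3$ is large in terms of $C_2$ and $n$. The interval $[1,\Lambda^n]$ is
covered by $O(s)$ ranges of ratio $\omega$. So we need only consider solutions with
$h(x)\geq\Lambda^n$.

Let $W_0\subset K^{n+1}$ be the hyperplane (\ref{unit}), which has height $0$. Let
$r(x)$ be the least $r$ for which there is a subspace $W$ with
\begin{equation}\label{W}
x\in W\subset W_0,\qquad\dim W=r,\qquad h(W)\leq\Lambda^{-r}h(x).
\end{equation}
Then $2\leq r(x)\leq n$, because the line through $x$ has height $h(x)$. By the
remark above, it is enough to show that there are no $m$ solutions with the same
$r=r(x)$ whose consecutive heights have ratios at least $\omega$.

Consider one solution $x$, with $W$ as in (\ref{W}). We identify $W$ with $K^r$ by
means of $r$ of the coordinates, and write $x'$ for the image of $x$. The $n+1$
coordinate functions become nonzero linear forms $\ell_0,\dots,\ell_n$ on $K^r$; let
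$\LL$ be the set of these forms. Up to sign, their nonzero coefficients are
Pl\"ucker coordinates of $W$ divided by a fixed one. Hence $h(\LL)\leq h(W)$ and
$h(x)\leq h(x')+h(W)+\log r$. It follows that
\begin{equation}\label{compare}
\tfrac12h(x)\leq h(x')\leq h(x),\qquad1+h(\LL)\leq4\Lambda^{-r}h(x').
\end{equation}

We claim that $x'$ satisfies (\ref{schmidt}) in dimension $r$, with
$\varepsilon=1/n$ and with forms from $\LL$. First, the matroid of
$\ell_0,\dots,\ell_n$ is connected. For otherwise $W$ would be the direct sum of its
projections on two complementary nonempty sets of coordinates. Both projections of
$x$ would then lie in $W_0$, and $x$ would be degenerate.

Next, since $h(x)\leq\sum_{b=1}^nh(x_0:x_b)$, there is an index $b$ with
$h(x_0:x_b)\geq h(x)/n$. Any two elements of a connected matroid lie in a common
circuit (see~\cite[Chapter 4]{Ox}). Take a circuit containing $0$ and $b$, remove
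$b$, and extend what is left to a basis $J\cup\{0\}$. Then $J\cup\{b\}$ is also a
basis. At a place $v\in S$ we use the first basis if $|x_0|_v\leq|x_b|_v$, and the
second otherwise. All the $x_j$ are $S$-units, so by the product formula the left
side of (\ref{schmidt}) equals
\[
rh(x')-\sum_{v\in S}\log\min\{|x_0|_v,|x_b|_v\}=rh(x')+h(x_0:x_b)
\geq\Big(r+\frac1n\Big)h(x').
\]
This proves the claim.

Suppose now that $m$ solutions as above exist. By (\ref{compare}) we may apply
Lemma~\ref{moving} to their images $x'$, with $\delta=4\Lambda^{-r}$. For one of
them, $x'$ lies in a subspace of dimension $r'<r$ and of height at most
$4m^{C_2m}\Lambda^{-r}h(x)$. The corresponding subspace $W'\subset W$ contains $x$
and satisfies
\[
h(W')\leq4m^{C_2m}\Lambda^{-r}h(x)+O(1+h(W))\leq\Lambda^{1-r}h(x)
\leq\Lambda^{-r'}h(x),
\]
provided that $C_3$ is large. This contradicts the definition of $r(x)$.
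\end{proof}

In the next statement the choice of the forms $L_{v,j}$ may depend on the point.

\begin{corollary}\label{subspace}
Let $\LL$ be a finite set of nonzero linear forms on $K^n$, where $n\geq2$, and let
$\varepsilon,\delta_0>0$. Consider the points of $\PP^{n-1}(K)$ which satisfy
{\rm(\ref{schmidt})} with forms from $\LL$, and which lie in no proper subspace of
height at most $\delta_0h(x)$. They occupy at most $Cs$ ranges of ratio $Cs^2$,
where $C$ depends only on $K,\LL,\varepsilon,\delta_0$.
\end{corollary}
\begin{proof}
Let $C'$ be the constant of Lemma~\ref{moving}. Apply that lemma with
$m=\lceil C's\rceil$, $\LL_i=\LL$ and $\delta=\delta_0m^{-C'm}$ to the points with
$h(x)\geq(1+h(\LL))/\delta$. The smaller heights are covered by $O(s)$ ranges of
ratio $C'm^2$.
\end{proof}

For $n=2$ and $\delta_0=1/2$ the condition on subspaces holds for every point of
positive height. So in the setting of the theorems of Roth and Ridout the corollary
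applies to all the solutions.

\section{Examples}
We first show that the number of ranges in Theorem~\ref{main} has the right order.
Let $K=\Q$, $s\geq n+4$ and $M=\lfloor(s-n-1)/3\rfloor$, and let $\omega>1$ be
arbitrary. By Chen's theorem~\cite{Chen} there are infinitely many primes $p$ such
that $p+2$ has at most two prime factors. Each of them gives the solution
\[
\big((n-1)p:\underbrace{2:\cdots:2}_{n-1}:-(n-1)(p+2)\big)
\]
of (\ref{unit}). It is nondegenerate, since exactly one coordinate is negative, and
its height is $\log p+O(1)$. Choose $M$ such primes $p_i$ so far apart that the
heights are at least $1$ and have consecutive ratios greater than $\omega$. The
infinite place and the primes dividing $2(n-1)\prod_ip_i(p_i+2)$ are contained in a
set $S$ of $s$ places. For this set at least $M$ ranges of ratio $\omega$ are needed.

For ranges of ratio $2$, Theorem~\ref{main} gives the bound $O(s\log2s)$. We do not
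know whether the logarithm can be removed.

As a second example, let $b_1,\dots,b_n$ be distinct positive integers, where
$n\geq2$, and put $u(t)=b_1^t+\cdots+b_n^t$. The point
$(b_1^t:\cdots:b_n^t:-u(t))$ is a nondegenerate solution of (\ref{unit}), of height
$ct+O(1)$ with $c>0$. Let $t_1,\dots,t_M$ be any positive integers with
$t_{i+1}\geq2t_i$, where $M\geq2$. We take for $S$ the infinite place and the primes
dividing $b_1\cdots b_nu(t_1)\cdots u(t_M)$, and obtain $M\ll s\log2s$. Hence
\[
\#\{p:\ p\mid u(t_1)\cdots u(t_M)\}\gg\frac{M}{\log M},
\]
with a constant depending only on the $b_j$. The bound $c(n)^s$ for the number of
solutions gives only $\gg\log M$.

Our last example concerns iteration. Let $\varphi\in K(z)$ have degree $d\geq2$, and
suppose that its second iterate is not a polynomial. Silverman proved that every
orbit of $\varphi$ contains only finitely many $S$-integers (see~\cite{Sil}). Hsia
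and Silverman~\cite{HS} gave a bound which is explicit in the height of $\varphi$,
and which for fixed $\varphi$ is $O(4^s)$.

\begin{corollary}
With $\varphi$ as above, for every $z\in\PP^1(K)$ with infinite orbit the number of
$l\geq0$ such that $\varphi^l(z)$ is an $S$-integer is at most
$C(K,\varphi)\,s\log2s$.
\end{corollary}
\begin{proof}
Some iterate $\varphi^k=F/G$ has at least three distinct poles
(see~\cite[Section 3.7]{Sil}). Here $F$ and $G$ are coprime binary forms. Over a
finite extension $K'$, write $G$ as a product of linear forms. Three of these,
pairwise nonproportional, satisfy a relation $a_0\ell_0+a_1\ell_1+a_2\ell_2=0$ with
$a_0a_1a_2\neq0$.

Let $S'$ consist of the places of $K'$ above $S$ and of a fixed finite set. We choose
the latter so that the ring of $S'$-integers is principal and contains the
coefficients of $F$ and of the linear factors of $G$, and so that the $a_j$ and the
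resultant of $F$ and $G$ are $S'$-units. Then $|S'|\ll s$.

Suppose that $\varphi^l(z)$ is an $S$-integer, with $l\geq k$. Write
$\varphi^{l-k}(z)=(X:Y)$ with coprime $S'$-integers $X,Y$. Then $F(X,Y)$ and
$G(X,Y)$ are coprime, so $G(X,Y)$ is an $S'$-unit. The three numbers
$a_j\ell_j(X,Y)$ therefore solve (\ref{unit}) in $S'$-units. The height of this
solution is $d^{\,l-k}\hat h(z)+O(1)$, where $\hat h$ is the canonical height of
$\varphi$. By Northcott's theorem $\hat h(z)$ exceeds a positive constant depending
only on $K$ and $\varphi$. Hence bounded heights account for $O(1)$ values of $l$,
and each of the $O(s)$ ranges in Theorem~\ref{main} accounts for $O(\log2s)$ values.
\end{proof}

\end{document}
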